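\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathfrak{D}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\numberwithin{equation}{section}

\begin{document}

\title{Pencils and rational maps on a product of two very general curves}
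\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a curve dominating two very general curves of genera $g_1$ and $g_2$ has gonality at least $g_1g_2/4$, which is asymptotically optimal. For all sufficiently large genera, odd or even, we prove that the degree of irrationality of the product of the two curves is exactly the product of their gonalities, and we determine all maps of minimal degree.
\end{abstract}

\maketitle

\section*{Introduction}

The \emph{degree of irrationality} $\irr(X)$ of an $n$-dimensional variety is the least degree of a dominant rational map $X\dashrightarrow\P^n$. For a curve it is the gonality, and a map computing it is called \emph{gonal}. If $C_1$ and $C_2$ have genera $g_1,g_2$ and gonalities $a_1,a_2$, a product of gonal maps shows that
\[ \irr(C_1\times C_2)\ \le\ a_1a_2 . \]
Chen and Martin \cite{CM23} proved that equality holds for hyperelliptic curves, and for curves with indecomposable gonal maps whose genera exceed a bound cubic in the gonalities. They asked whether it holds for very general curves, and what the maps of minimal degree are \cite[Question 3.2]{CM23}. Here $a_i=\lfloor (g_i+3)/2\rfloor$, so the expected answer is about $g_1g_2/4$. Their method of tracing $2$-forms gives a lower bound of about $a_1+a_2$; see \cite[\S4]{CM25}.

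The preimage of a general line under a map $C_1\times C_2\dashrightarrow\P^2$ dominates both factors. This leads to a question of Lazarsfeld and Martin \cite{LM23}: how small can the gonality of such a curve be? A fiber product of gonal maps has gonality at most $a_1a_2$, and they conjectured a lower bound $c\,g_1g_2$ for some $c>0$. Our first result shows that fiber products are asymptotically optimal.

\begin{Lthm}\label{thm:A}
Let $C_1,C_2$ be very general curves of genera $g_1,g_2\ge2$. Every curve $\Gamma$ which dominates both $C_1$ and $C_2$ satisfies
\[ \gon(\Gamma)\ \ge\ \frac{g_1g_2}{4}. \]
\end{Lthm}

\noindent In particular, every variety dominating $C_1\times C_2$ has degree of irrationality at least $g_1g_2/4$.

Our main theorem removes the error term and answers both questions of Chen and Martin for two curves of large genus.

\begin{Lthm}\label{thm:B}
Let $C_1,C_2$ be very general curves with $\min\{g_1,g_2\}\ge20$ and $\max\{g_1,g_2\}\ge5000$. Let $\varphi\colon C_1\times C_2\dashrightarrow\P^2$ be a dominant rational map of degree $d\le (g_1+3)(g_2+3)/4$. After possibly exchanging the curves:
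\begin{enumerate}[label=\textup{(\roman*)}]
\item $\varphi$ factors through a rational map $C_1\times C_2\dashrightarrow C_1\times\P^1$ over $C_1$.
\item One has $d\ge a_1a_2$. Consequently
\[ \irr(C_1\times C_2)\ =\ \gon(C_1)\cdot\gon(C_2). \]
\item If $d=a_1a_2$, then up to a birational transformation of the target
\[ \varphi(p,q)=\big(f_1(p),\ \mu_p(f_2(q))\big), \]
where $f_1,f_2$ are gonal maps and $\mu\in\mathrm{PGL}_2(\C(C_1))$.
\end{enumerate}
\end{Lthm}

\noindent The bounds $20$ and $5000$ have not been optimized. Some restriction is needed, since a product of two elliptic curves has degree of irrationality $3$ \cite{Lee26,HJY26}. We do not determine the exact value in the remaining genera, or for more than two factors.

\begin{remark}
The twist $\mu$ in (iii) cannot be omitted. If $u\in\C(C_1)\setminus\C(f_1)$, then $(f_1(p),f_2(q)+u(p))$ has degree $a_1a_2$. It is not equivalent to a product, because a general fiber projects to more than $a_2$ points of $C_2$. Note also that $\P^2$ may be replaced by any surface with $p_g=q=0$, since such a target is rational by a theorem of Lee and Pirola \cite{LP16}.
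\end{remark}

The idea is to differentiate a pencil on $\Gamma$ with respect to the moduli of both curves. This attaches to every $2$-form $\eta$ vanishing on \emph{two} fibers of the pencil a companion $F(\eta)$, which vanishes along a general fiber of either projection whenever $\eta$ does. Vanishing along such a fiber therefore costs twice what one expects, and Theorem~\ref{thm:A} follows by counting dimensions. The count falls short of $a_1a_2$ by a term which grows with the genera. To prove Theorem~\ref{thm:B} we show that a smaller map would make a refined count nearly sharp, and that this forces two general fibers of $\varphi$ onto a fiber product of very special type.

The identity defining $F$ belongs to the theory of infinitesimal invariants of cycles \cite{Gri83,Voi94,GG03}, which refines Mumford's trace argument \cite{Mum69}. Evaluating such invariants on Schiffer variations goes back to Griffiths \cite{Gri83} and Collino--Pirola \cite{CP95}. We derive what is needed directly from the residue theorem.

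\subsection*{Outline}
In \S1 we recall some properties of very general curves and establish the basic identity. The two theorems are proved in \S2, and \S3 lists some open problems. Curves are smooth, projective and irreducible over $\C$, unless they are described as divisors on a surface.

\section{Background}

\subsection{Very general curves}
Throughout, $g_1,g_2\ge2$ and the pair $(C_1,C_2)$ lies on no proper closed subset of $M_{g_1}\times M_{g_2}$ defined over $\overline{\mathbb Q}$. Put
\[ X=C_1\times C_2,\qquad K_i=K_{C_i},\qquad H_i=H^0(K_i),\qquad H=H^0(K_X)=H_1\otimes H_2. \]
We call $\{p\}\times C_2$ a \emph{vertical} fiber and $C_1\times\{q\}$ a \emph{horizontal} fiber. The following facts are classical.
\begin{enumerate}
\item[(F1)] For every line bundle $L$ on $C_i$, the map $H^0(L)\otimes H^0(K_i-L)\to H_i$ is injective \cite{Gie82}. Thus $h^0(L)h^1(L)\le g_i$. The gonality is $a_i=\lfloor(g_i+3)/2\rfloor>g_i/2$.
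\item[(F2)] The two Jacobians are simple and not isogenous (see \cite{CGT92}). Hence every morphism $C_1\to\Pic(C_2)$ or $C_2\to\Pic(C_1)$ is constant, and a map of degree at least $2$ from $C_i$ onto a curve has rational target. If $g_i\ge3$, then $C_i$ has no nontrivial automorphism.
\end{enumerate}
Recall also that a curve dominating $C_i$ has gonality at least $a_i$.

\subsection{Schiffer variations}
It is convenient to describe first-order deformations by derivations $\partial$ of the field $\C$. A \emph{lift} of $\partial$ to a curve $C$ is a derivation of $\C(C)$ extending $\partial$. It is \emph{regular} at a point if it preserves the local ring. Two lifts differ by a rational vector field. Each lift is regular outside a finite set, and at each point some lift is regular. A lift therefore has a \emph{principal part}, which is a finite collection of principal parts of vector fields. Its class in $H^1(T_C)$ is the Kodaira--Spencer class of $\partial$.

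The curves $C_1,C_2$ are defined over the algebraic closures $k_1,k_2$ of their fields of moduli, and these fields are algebraically independent. Since the curves are very general, there is a $\C$-vector space $\D_1$ of derivations of $\C$ killing $k_2$ which maps isomorphically onto $H^1(T_{C_1})$. Given a principal part $\xi$ on $C_1$, there is then a unique $\partial_\xi\in\D_1$ admitting a lift to $C_1$ with principal part $\xi$. This lift $\partial^1_\xi$ is unique. We write $\partial^2_\xi$ for the lift to $C_2$ which kills $k_2(C_2)$; it is regular everywhere. All of these depend linearly on $\xi$. We choose $\D_2$ and make the same definitions with the curves exchanged.

Fix a nonzero rational $1$-form on each $C_i$, and use it to evaluate differentials at general points. The \emph{Schiffer variation} at $p\in C_i$ is the principal part $\xi$ with a simple pole at $p$, normalized by $\Res_p(\xi\psi)=\psi(p)$ for quadratic differentials $\psi$ regular at $p$. The Schiffer variations at general points span $H^1(T_{C_i})$.

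\subsection{A reciprocity law}\label{sec:rec}
Let $\Gamma$ be a curve with nonconstant maps
\[ x\colon\Gamma\to C_1,\qquad y\colon\Gamma\to C_2,\qquad \tau\colon\Gamma\to\P^1,\qquad d=\deg\tau, \]
such that $(x,y,\tau)$ is birational onto its image. Let $\overline\Gamma\subset X$ be the image of $(x,y)$. Choose a countable algebraically closed field of definition $k\supset k_1,k_2$, and choose $t,t'\in\C$ algebraically independent over $k$. We take the $\D_i$ to be spanned by derivations which preserve $k$ and kill $t,t'$. Set
\[ Z_t=\tau^{-1}(t),\qquad Z=Z_t\cup Z_{t'},\qquad \vartheta=\frac{d\tau}{\tau-t}-\frac{d\tau}{\tau-t'} . \]
The maps $x,y,\tau$ are unramified along $Z$, and we identify $Z$ with a set of $2d$ distinct smooth points of $\overline\Gamma$. Our main object is
\[ I=\{\eta\in H:\ \eta\text{ vanishes on }Z\}. \]

A \emph{motion} is a triple $n=(\partial^0,\partial^1,\partial^2)$ of lifts of one derivation to $\P^1$, $C_1$ and $C_2$, with $\partial^0$ regular everywhere. It is \emph{regular} if $\partial^1$ and $\partial^2$ are also regular everywhere. The three lifts extend uniquely to $\C(\Gamma)$, and $n^i=\partial^i-\partial^0$ is a rational vector field on $\Gamma$. For $\omega_i\in H_i$, pulled back to $\Gamma$, define rational $1$-forms on $C_1$ and on $C_2$ by
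\[ \theta_n(\omega_2)=\Tr_x\big(\omega_2(n^2)\,\vartheta\big),\qquad \theta'_n(\omega_1)=\Tr_y\big(\omega_1(n^1)\,\vartheta\big). \]
A principal part $\xi$ on either curve gives the motion $(\partial^0,\partial^1_\xi,\partial^2_\xi)$ with $\partial^0\tau=0$. We write $\delta_p$ and $\delta'_q$ for the motions given by the Schiffer variations at $p\in C_1$ and $q\in C_2$.

\begin{lemma}\label{lem:reg}
Suppose that $\partial^2$ is regular along $y(x^{-1}(p))$. Then $\theta_n(\omega_2)$ has at most a simple pole at $p$, with residue $\sum\pm\,\omega_2(n^2)(z)$, where the sum runs over $z\in Z\cap x^{-1}(p)$.
\end{lemma}

\begin{proof}
Let $z\in x^{-1}(p)$. If $z\in Z$, then $n^2$ is regular at $z$ and $\vartheta$ has residue $\pm1$. Otherwise, choose a lift $\partial^z$ to $\Gamma$ which is regular at $z$, and put $w^i=\partial^i-\partial^z$. Both $\partial^2$ and $\partial^z$ send a local coordinate of $C_2$ into $\mathcal O_{\Gamma,z}$, so $\omega_2(w^2)$ is regular at $z$. Likewise $\vartheta(w^0)$ is regular at $z$, and hence so is
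\begin{equation}\label{eq:minor}
\omega_2(n^2)\,\vartheta=\omega_2(w^2)\,\vartheta-\vartheta(w^0)\,\omega_2 .
\end{equation}
Traces of regular forms are regular.
\end{proof}

\begin{proposition}\label{prop:rec}
Let $\eta\in I$, and let $p,p'\in C_1$ and $q\in C_2$ be general. Then
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\theta_n(\eta(p,\cdot))(p)=0$ for every regular motion $n$;
\item $\theta_{\delta_{p'}}(\eta(p,\cdot))(p)=\theta_{\delta_p}(\eta(p',\cdot))(p')$;
\item $\theta_{\delta'_q}(\eta(p,\cdot))(p)=-\theta'_{\delta_p}(\eta(\cdot,q))(q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $n$ be a regular motion, or $\delta_{p'}$, or $\delta'_q$. Near a point $z\in\Gamma$, define vector fields $v^i$ for $\delta_p$ and $w^i$ for $n$ as in the last proof. Consider the rational $1$-form
\[ \Omega=\det\begin{pmatrix}\omega_1(v^1)&\omega_2(v^2)&\vartheta(v^0)\\ \omega_1(w^1)&\omega_2(w^2)&\vartheta(w^0)\\ \omega_1&\omega_2&\vartheta\end{pmatrix}. \]
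Changing an auxiliary lift $\partial^z$ adds a multiple of the last row to another row, so $\Omega$ is well defined on $\Gamma$. At $z\in Z$ we may take $\partial^z=\partial^0$. The residue there is $c_z\,\omega_1(z)\omega_2(z)$, with $c_z$ independent of the $\omega_i$.

Away from $Z$, an entry can have a pole only where the corresponding lift does. Over $p$ only the top left entry has a pole, and its principal part is pulled back from $C_1$. By \eqref{eq:minor} its cofactor is $\omega_2(n^2)\vartheta$, so the residues over $p$ add up to $\omega_1(p)\,\theta_n(\omega_2)(p)$. In the same way, $n=\delta_{p'}$ contributes $-\omega_1(p')\,\theta_{\delta_p}(\omega_2)(p')$ over $p'$, and $n=\delta'_q$ contributes $\omega_2(q)\,\theta'_{\delta_p}(\omega_1)(q)$ over $q$. Apply the residue theorem and extend linearly in $\omega_1\otimes\omega_2$. For $\eta\in I$ the terms along $Z$ vanish.
\end{proof}

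For $v\in H_2$ and $\omega\in H_1$ put
\[ \Phi_p(v)(q)=\theta_{\delta'_q}(v)(p),\qquad \Phi'_q(\omega)(p)=-\theta'_{\delta_p}(\omega)(q). \]
These are rational in $(p,q)$. Indeed, the lifts making up $\delta'_q$ are obtained from finitely many fixed lifts by taking a linear combination and adding the vector field with a prescribed principal part, and both steps are rational in $q$. By (c), every $\eta\in I$ has a companion
\begin{equation}\label{eq:F}
F(\eta)(p,q)\ =\ \Phi_p(\eta(p,\cdot))(q)\ =\ \Phi'_q(\eta(\cdot,q))(p).
\end{equation}
Thus \emph{on a general fiber of either projection, $F(\eta)$ depends only on the restriction of $\eta$ to that fiber.}

\begin{lemma}\label{lem:pole}
For general $p$, the quadratic differential $\Phi_p(v)$ on $C_2$ has at most simple poles, all in $y(x^{-1}(p))$. If $v(q)\ne0$, then the residue of $\Phi_p(v)/v$ at $q$ is $-\sum\vartheta(z)$, summed over the points $z\in\Gamma$ above $(p,q)$. Here $\vartheta$ is evaluated using the fixed $1$-form on $C_1$.
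\end{lemma}

\begin{proof}
Let $z\in x^{-1}(p)$, and let $u$ be a coordinate on $C_2$ centered at $y(z)$. For a principal part $\xi$ on $C_2\setminus\{y(z)\}$ with motion $n$, consider the number $du(n^2)(z)$. It is linear in $\xi$, and it equals $du(w)(y(z))$ if $\xi$ is the principal part of a rational vector field $w$. By Serre duality and the residue theorem, this functional is given by a quadratic differential $\psi_z\in H^0(2K_2+y(z))$ with polar part $-du^2/u$. The lemma follows, because $\Phi_p(v)=\sum_z (v/du)(z)\,\vartheta(z)\,\psi_z$.
\end{proof}

Finally, the regular motion $\big(-\frac{\tau-t'}{t-t'}\frac{d}{d\tau},0,0\big)$ has $\theta_n=G_t$, where
\[ G_t(v)=\Tr_x\Big(\frac{v}{\tau-t}\Big). \]
We regard $G_t$ as a $1$-form on $C_1$ with values in $H_2^\vee$. By (a), the functionals $G_t(p)$ and $G_{t'}(p)$ kill $\eta(p,\cdot)$ for all $\eta\in I$.

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

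\subsection{Proof of Theorem \ref{thm:A}}
We keep the notation of \S\ref{sec:rec}. Let $\nu$ be the degree of $\Gamma$ over its image in $C_1\times\P^1$.

\begin{lemma}\label{lem:half}
Assume that $\nu\le g_2/2$, and let $p$ be general. If $\Phi_p(v)/v$ is the same for all nonzero $v$ in a subspace $V\subseteq H_2$, then $\dim V\le g_2/2$.
\end{lemma}

\begin{proof}
Suppose not. Subspaces with different ratios meet trivially, so there is a unique maximal such subspace $V_p$ of dimension $>g_2/2$. The $V_p$ form a subbundle of $H_2\otimes\mathcal O_{C_1}$, and the ratios form a rational $2$-form $\alpha$ on $X$. By (F1), the base divisor $B_p$ of $V_p$ has $h^0(B_p)=1$, and hence degree $<g_2/2$. By (F2), $B_p=B$ is independent of $p$.

The map $y$ takes at least $a_2>\deg B$ values on $Z_t$, since the image of $\Gamma$ in $C_2\times\P^1$ dominates $C_2$. Choose $z_0=(p_0,q_0)\in Z_t$ with $q_0\notin B$. Exactly $\nu$ points $z\in Z$ lie over $p_0$. As $\dim V_p>\nu$, the subbundle has a local section $v$ such that $v(p_0)$ is nonzero and vanishes at the corresponding points $y(z)$. By Lemma~\ref{lem:reg}, $\alpha=\Phi(v)/v$ has no pole along $\{p_0\}\times C_2$.

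By Lemma~\ref{lem:pole}, the non-vertical poles of $\alpha$ lie on $\overline\Gamma$ and $C_1\times B$. So near $z_0$ the form $\alpha$ has only a simple pole along the smooth curve $\overline\Gamma$, and its residue along $\overline\Gamma$ is regular at $z_0$. On the other hand, Lemma~\ref{lem:pole} identifies this residue with $\pm\Tr_{\Gamma/\overline\Gamma}\vartheta$, which has a pole at $z_0$.
\end{proof}

For a subspace $J\subseteq I$, let $J(l)$ consist of the elements vanishing on $l$ general horizontal fibers. Let $c(l)$ be the dimension of the restriction of $J(l)$ to a general vertical fiber. A nonzero subspace of $I$ has \emph{rank one} if $F(\eta)/\eta$ is the same for all its nonzero elements, and \emph{rank two} otherwise.

\begin{lemma}\label{lem:drop}
Assume that $\nu\le g_2/2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $J(l)$ has rank $j\in\{1,2\}$, then $c(l+1)\le c(l)-j$.
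\item If $J(l)$ has rank one and $J(l+1)\ne0$, then $c(l)\le g_2/2-l$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\eta(\cdot,q)=0$, then $F(\eta)(\cdot,q)=0$ by \eqref{eq:F}. So $v=\eta(p,\cdot)$ satisfies $v(q)=\Phi_p(v)(q)=0$. For general $(p,q)$ these equations impose $j$ conditions on the restriction of $J(l)$, which proves (a).

For (b), take $l+1$ general points of $C_2$. The spaces defined by any $l$ of them share a nonzero element, so they have the same ratio $\alpha=F(\eta)/\eta$. Replacing one point at a time, we see that $\alpha$ does not depend on the $l$ general points defining $J(l)$. The space $\{v\in H_2:\Phi_p(v)=\alpha(p,\cdot)v\}$ has dimension at most $g_2/2$ by Lemma~\ref{lem:half}, and the restriction of $J(l)$ lies in its subspace vanishing at $l$ general points.
\end{proof}

We now prove Theorem~\ref{thm:A}. Suppose that $\tau\colon\Gamma\to\P^1$ has degree $d<g_1g_2/4$. Replacing $\Gamma$ by the normalization of its image in $X\times\P^1$, we are in the situation of \S\ref{sec:rec}. Since $d/\nu\ge a_1$, we have $\nu<g_2/2<a_2$. Any $\nu$ points of $C_2$ therefore impose independent conditions on $H_2$, so the residues of $G_t$ along $x(Z_t)$ are nonzero. Taking $J=I$, we get $c(0)\le g_2-1$.

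Let $l=\lfloor g_2/2\rfloor$ and suppose that $I(l)\ne0$. If $I(l-1)$ had rank one, Lemma~\ref{lem:drop} would give $2\le c(l-1)\le g_2/2-l+1<2$. So $I(0),\dots,I(l-1)$ all have rank two, and $c(l)\le g_2-1-2l\le0$, a contradiction. Thus $I(l)=0$. This says that a subspace of $H$ of dimension $g_1(g_2-l)$ restricts injectively to $Z$. Hence $2d\ge g_1g_2/2$, contrary to our assumption. \qed

\subsection{Proof of Theorem \ref{thm:B}}
We begin by reducing the theorem to the following statement.

\begin{proposition}\label{prop:main}
Under the hypotheses of Theorem~\ref{thm:B}, one of the projections of $X$ fails to be injective on a general fiber of $\varphi$.
\end{proposition}

Grant this, say for the first projection, and let $S$ be the image of $X$ in $C_1\times\P^2$. The map from $C_2$ to a general fiber of $S\to C_1$ has degree at least $2$. By (F2) the fiber is rational, so $S$ is birational to $C_1\times\P^1$ over $C_1$. This is (i). The map $X\dashrightarrow S$ has degree at least $a_2$. Restricting to a general line shows that $S\to\P^2$ has degree at least $a_1$, which gives (ii).

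Suppose that $d=a_1a_2$. Gonal pencils are complete, so by (F2) the pencils on the vertical fibers all come from one gonal map $f_2$, and $\C(S)=\C(C_1)(f_2)$. The fibers of $S\to\P^2$ project to linearly equivalent divisors of degree $a_1$ on $C_1$. Hence $M=\C(\P^2)$ contains a gonal map $f_1$, and comparing degrees gives $\C(S)=M\otimes_{\C(f_1)}\C(C_1)$. So $M$ is a function field of genus zero over $\C(f_1)$, and $M=\C(f_1,w)$ by Tsen's theorem. Since $w$ and $f_2$ both generate $\C(S)$ over $\C(C_1)$, we obtain (iii).

\medskip
It remains to prove Proposition~\ref{prop:main}. \emph{From now on we assume that both projections are injective on a general fiber of $\varphi$}, and we label the curves so that $g_1\ge g_2$.

Let $k_0\supset k_1,k_2$ be a countable algebraically closed field of definition of $\varphi$, and let $\tau,s$ be affine coordinates on $\P^2$. Choose $b_0,b_1$ algebraically independent over $k_0$, and let $\Gamma$ be the normalization of the preimage of the line $s=b_0+b_1\tau$. We apply \S\ref{sec:rec} with $k=\overline{k_0(b_0,b_1)}$. Then $Z$ is the union of two generic fibers of $\varphi$, and both $x$ and $y$ are injective on $Z$. In particular Lemmas~\ref{lem:half} and~\ref{lem:drop} apply in both directions. Theorem~\ref{thm:A} gives $d\ge g_1g_2/4$. Together with our hypotheses this implies
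\begin{equation}\label{eq:num}
d>4g_1+8g_2,\qquad d+2g_1<a_1(g_2-1),\qquad d+2g_2<a_2(g_1-1).
\end{equation}

We need two further kinds of motions. For a principal part on $C_1$ with derivation $\partial\in\D_1$, the associated motion has
\[ \theta_n=M^\partial_t-M^\partial_{t'},\qquad\text{where}\quad M^\partial_t(v)=\Tr_x\Big(\frac{(\partial^2\tau)\,v}{\tau-t}\Big) \]
and $\partial^2$ is the lift killing $k_2(C_2)$. We can also rotate the line. Take a derivation killing $k_0$ and $t'$ with $\partial b_1=1$ and $\partial b_0=-t'$, and use the lifts killing $\tau$, $k_0(C_1)$ and $k_0(C_2)$ respectively. This motion is regular, and $\partial^0s=\tau-t'$. For a nonconstant $u\in k_0(C_2)$, write $du=u_\tau\,d\tau+u_s\,ds$ on $X$. Then $du(n^2)=-(\tau-t')u_s$, whence
\[ \theta_n=-(t-t')\,\widetilde G_t,\qquad\text{where}\quad \widetilde G_t(v)=\Tr_x\Big(\frac{\kappa\, v}{\tau-t}\Big),\quad \kappa=\frac{u_s}{u_\tau+b_1u_s}. \]

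For general $p$, the rational function $t\mapsto G_t(p)$ has poles at the distinct points $\tau(z)$ with $z\in x^{-1}(p)$. Its residues are nonzero multiples of the evaluations at the points $y(z)$. These points move in a linear system by (F2), so they impose at least $g_2/2$ conditions on $H_2$ by (F1). Hence \emph{the $G_t(p)$ for three general values of $t$ are linearly independent.}

\begin{definition}
Put $e_2=2$ if, for general $p$, the functionals $\widetilde G_t(p)$ and $M^\partial_t(p)-M^\partial_{t'}(p)$, for all $\partial\in\D_1$, lie in the span of $G_t(p)$ and $G_{t'}(p)$. Otherwise put $e_2=3$. Define $e_1$ by exchanging the curves. Finally, let $2d-r$ be the number of conditions that $Z$ imposes on $H$, so that $r$ is the dimension of the space of linear relations among these conditions.
\end{definition}

When $e_2=3$ we will gain one condition on each vertical fiber. The next proposition provides a substitute when $e_2=2$.

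\begin{proposition}\label{prop:rel}
If $e_2=2$, then $r\ge g_1-\sqrt{2g_1}$. If $e_1=2$, then $r\ge g_2-\sqrt{2g_2}$.
\end{proposition}

\begin{proof}
The two proofs are the same, so assume that $e_2=2$. Since $t,t'$ are algebraically independent over $k$, the linear dependences hold identically in $t,t'$. Introducing a third value and using the independence of the three forms $G$, we find
\begin{equation}\label{eq:chi}
\widetilde G_t=\widetilde\chi\,G_t,\qquad M^\partial_t-M^\partial_{t'}=\chi^\partial_tG_t-\chi^\partial_{t'}G_{t'}.
\end{equation}
Here $\widetilde\chi$ and $\chi^\partial_t$ are rational functions on $C_1$, and $\chi_t^\partial$ is rational in $t$, linear in $\partial$, and independent of $t'$.

\smallskip
\emph{Step 1: the zeros of $G_t$.}
Put $D=x(Z_t)$ and $D'=x(Z_{t'})$. By Lemma~\ref{lem:reg}, $G_t$ and $\widetilde G_t$ are sections of $K_1(D)\otimes H_2^\vee$; they have no poles on $D'$ because they do not involve $t'$. Let $B$ be the zero divisor of $G_t$, which is disjoint from $D$ and $D'$. The section $G_t$ defines a map $\gamma\colon C_1\to\P^{g_2-1}$ of degree less than $d+2g_1$. For $z\in Z_t$ it sends $x(z)$ to the canonical image of $y(z)$, so it is nondegenerate. If $\gamma$ were not birational onto its image, its degree would be at least $a_1(g_2-1)$ by (F2). By \eqref{eq:num}, $\gamma$ is birational onto its image.

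We claim that $h^0(B)\ge2$. We have $\widetilde\chi\in H^0(B)$, and $\widetilde\chi(x(z))=\kappa(z)$ for $z\in Z_t$. If $\widetilde\chi$ were constant, the tangent line field of the horizontal fibers would be pulled back from $\P^2$. Let $R$ be the image of a general horizontal fiber. Every curve of $X$ dominating $R$ would then be a horizontal fiber. Each maps birationally to $R$, because $y$ separates the points of a general fiber of $\varphi$. Since $C_1$ has no automorphisms, $x$ would be constant on that fiber of $\varphi$, a contradiction.

By \eqref{eq:chi} and Lemma~\ref{lem:reg}, the forms $\chi^\partial_tG_t$ and $\chi^\partial_{t'}G_{t'}$ have the same principal parts away from $D\cup D'$. Let $P$ be the least effective divisor which bounds these poles for all $\partial\in\D_1$. The first form is regular along $D'$ and the second along $D$, so the first has at most simple poles along $D$. Thus
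\[ \chi^\partial_t\in H^0(B+P). \]

\emph{Step 2: relations on one fiber.}
Let $\xi$ be a principal part on $C_1$ with poles bounded by $B+P$. Put $\partial=\partial_\xi$ and $w=\partial^1_\xi-\partial^2_\xi$, and consider the rational functions
\[ \Psi_\xi(v)=\Tr_x\Big(\frac{v(w)}{\tau-t}\Big),\qquad v\in H_2. \]
Let $u$ be a local coordinate on $C_1$. Comparing with a regular lift as in Lemma~\ref{lem:reg}, we see that $v(w)\,du-du(\xi)\,v$ is locally a regular form on $\Gamma$. So away from $D$, the function $\Psi_\xi(v)$ has the principal parts of the contraction $\langle G_t(v),\xi\rangle$. At $x(z)\in D$ it has at most a simple pole, whose coefficient is a fixed nonzero multiple of $v(w)(z)$. The residue theorem for $\Psi_\xi(v)\,\omega$, with $\omega\in H_1$, gives
\begin{equation}\label{eq:Lambda}
\sum_{z\in Z_t}c_z(\xi)\,\omega(z)v(z)\ =\ \sum_{p\in B+P}\Res_p\big(\langle G_t(v),\xi\rangle\,\omega\big)\ =:\ \Lambda_\xi(\omega\otimes v),
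\end{equation}
where $c_z(\xi)$ is linear in $\xi$ and vanishes exactly when $w(z)=0$.

Suppose that $\xi$ is bounded by $B$. Then $\Lambda_\xi=0$, so $c(\xi)$ is a relation supported on $Z_t$. We claim that
\begin{equation}\label{eq:inj}
c(\xi)=0\ \text{ and }\ \chi^{\partial}_t=0\quad\Longrightarrow\quad\xi=0.
\end{equation}
If $c(\xi)=0$, then $\Psi_\xi(v)$ is constant. Take $v$ defined over $k_2$, so that its Lie derivative along $\partial^2_\xi$ is zero. The Lie derivative $\mathcal L$ along $\partial^1_\xi$ commutes with $\Tr_x$. Cartan's formula for $w$, together with \eqref{eq:chi}, yields
\[ 0=d\Psi_\xi(v)=\mathcal L\,G_t(v)+\frac{\partial}{\partial t}M^\partial_t(v)=\mathcal L\,G_t(v)+\frac{\partial\chi^\partial_t}{\partial t}\,G_t(v)+\chi^\partial_t\,\frac{\partial G_t(v)}{\partial t}. \]
If moreover $\chi^\partial_t=0$, then $\partial^1_\xi$ kills all the ratios $G_t(v)/G_t(v')$. By Step 1 these generate $\C(C_1)$ over $\C$. The constants of $\partial^1_\xi$ are linearly disjoint from $\C$ over the algebraically closed field $\ker\partial$. So $C_1$ descends to $\ker\partial$, and $\partial^1_\xi$ is the lift killing the function field of this model. Such a lift is regular everywhere, which proves \eqref{eq:inj}. (This is a form of the rigidity argument of Arbarello and Cornalba \cite{AC81}.)

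By \eqref{eq:inj} and Riemann--Roch, the relations supported on $Z_t$ have dimension at least
\[ \deg B-h^0(B+P)=h^1(P)-h^0(P)-h^1(B+P). \]
By (F1), the map $H^0(B)\otimes H^0(K_1-B-P)\to H^0(K_1-P)$ is injective, so $h^1(B+P)\le h^1(P)/2$. We obtain at least $h^1(P)/2-h^0(P)$ independent relations on $Z_t$, and as many on $Z_{t'}$.

\smallskip
\emph{Step 3: relations between the two fibers.}
Now let $\xi$ be bounded by $B+P$. For $p\in P$, choose $\partial\in\D_1$ such that $\chi^\partial_t$ has the largest possible pole at $p$. Near $p$, $\xi$ is the principal part of $\chi^\partial_t\zeta$ for a regular vector field $\zeta$. Let $\xi'$ be the principal part supported on $P$ which is given near each such $p$ by $\chi^\partial_{t'}\zeta$. Then $\langle G_t,\xi\rangle$ and $\langle G_{t'},\xi'\rangle$ have the same principal parts. By \eqref{eq:Lambda} and its analogue for $t'$, the functional $\Lambda_\xi\in H^\vee$ lies in the spans of both $Z_t$ and $Z_{t'}$.

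Fix a general $v\in H_2$. As $\xi$ varies, $\langle G_t(v),\xi\rangle$ runs through all principal parts of functions with poles bounded by $P$. The $\Lambda_\xi$ therefore span a space of dimension at least $g_1-h^1(P)$. Altogether,
\[ r\ \ge\ g_1-h^1(P)+\max\{0,\ h^1(P)-2h^0(P)\}\ =\ g_1-\min\{h^1(P),\,2h^0(P)\}. \]
Since $h^0(P)h^1(P)\le g_1$, the minimum is at most $\sqrt{2g_1}$.
\end{proof}

We can now state the refined count. Let $J\subseteq I$ consist of the forms vanishing on $\{p_0\}\times C_2$ and on $C_1\times\{q_0\}$, where $p_0,q_0$ are general. Put
\[ m_i=g_i-e_i-2\ \ge\ g_i-5,\qquad \delta=g_1/40. \]

\begin{lemma}\label{lem:J}
The restrictions of $J$ to a general vertical fiber and to a general horizontal fiber have dimensions at most $m_2$ and $m_1$ respectively. Moreover
\[ \dim J\ \ge\ \tfrac12m_1m_2-\delta. \]
\end{lemma}

\begin{proof}
Let $\eta\in J$. By Proposition~\ref{prop:rec}(a) and (b), $v=\eta(p,\cdot)$ is killed by $G_t(p)$, $G_{t'}(p)$, $\widetilde G_t(p)$ and $\theta_{\delta_{p_0}}(p)$. As $p_0$ varies, the derivations of the $\delta_{p_0}$ span $\D_1$. So $v$ lies in a subspace of dimension $g_2-e_2>g_2/2$ which does not depend on $q_0$. By Lemma~\ref{lem:half}, the equations $v(q_0)=\Phi_p(v)(q_0)=0$ impose two further conditions. This gives the bound $m_2$, and the bound $m_1$ is symmetric.

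We have $\dim J\ge(g_1-1)(g_2-1)-2d+r$ and $2d\le(g_1+3)(g_2+3)/2$. Hence
\[ \tfrac12m_1m_2-\dim J\ \le\ \tfrac12(3-e_2)g_1+\tfrac12(3-e_1)g_2+16-r. \]
By Proposition~\ref{prop:rel}, the right side is at most $\sqrt{2g_1}+16$ if $e_2=2$, and at most $16$ if $e_2=3$. Both numbers are less than $\delta$, as $g_1\ge5000$.
\end{proof}

A space with these restrictions cannot have dimension much larger than $m_1m_2/2$. The next step extracts geometry from this near equality. Call a subspace of $H$ \emph{proportional} if its elements are multiples of one another by rational functions on $C_1$.

\begin{proposition}\label{prop:rigid}
The space $J$ contains a proportional subspace of dimension $>4g_1/9$.
\end{proposition}

\begin{proof}
Suppose not. By Lemma~\ref{lem:J}, for every $l$,
\begin{equation}\label{eq:Jl}
\dim J(l)\ \ge\ \tfrac12m_1(m_2-2l)-\delta.
\end{equation}
Fix the least $l$ for which $J(l)$ is zero or has rank one, and put $c=c(l)$. Lemma~\ref{lem:drop}(a) gives $c\le m_2-2l$.

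\smallskip
\emph{Case 1: $J(l)$ has rank one.}
By Lemma~\ref{lem:half} for $\Phi'$, each further horizontal fiber imposes at most $g_1/2$ conditions on $J(l)$. We first show that $c\le5$. If $c\ge2$, then $\dim J(l)\ge m_1-\delta>g_1/2$, so $J(l+1)\ne0$. Lemma~\ref{lem:drop}(b) then gives $m_2-2l\ge2c-5$. Since $J(l+c)=0$,
\[ \tfrac12cg_1\ \ge\ \dim J(l)\ \ge\ \tfrac12(g_1-5)(2c-5)-\delta, \]
which fails for $c\ge6$. Now $c(l+c-1)\le1$, so $J(l+c-1)$ is proportional. Its dimension is at least
\[ \tfrac12cm_1-\delta-\tfrac12(c-1)g_1\ \ge\ \tfrac12g_1-\delta-13\ >\ \tfrac49g_1, \]
a contradiction.

\smallskip
\emph{Case 2: $J(l)=0$.}
Here \eqref{eq:Jl} forces $m_2=2l$. Choose general points $q_1,\dots,q_l\in C_2$, and let $J_i\subseteq J$ consist of the forms vanishing on $C_1\times\{q_j\}$ for all $j\ne i$. Each $J_i$ has rank two and dimension at least $m_1-\delta$. As $c(l-1)=2$, it spans a two-dimensional $\C(C_1)$-subspace $N_i$ of $\C(C_1)\otimes H_2$. For general $q$, consider the $\C(C_1)$-linear map
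\[ s_q\colon\C(C_1)\otimes H_2\longrightarrow\C(C_1)^2,\qquad s_q(\eta)(p)=\big(\eta(p,q),\ \Phi_p(\eta(p,\cdot))(q)\big). \]
It is an isomorphism on each $N_i$, because $J_i$ has rank two. Since $s_{q_i}$ kills $N_j$ for $j\neq i$, the sum of the $N_i$ is direct.

By \eqref{eq:F}, the complex vector space $s_q(J)$ has dimension at most $m_1$. So each $s_q(J_i)$ has codimension at most $\delta$ in it. Fix $j$ and general points $q,q'$, and put
\[ E_q=(s_q|_{N_j})^{-1}\circ s_q\colon N_1\to N_j,\qquad T=E_{q'}^{-1}E_q\colon N_1\to N_1. \]
Then $T$ carries a subspace of codimension at most $2\delta$ in $J_1$ into $J_1$. Consequently
\[ W_b=\{\eta\in J_1:\ T\eta,\dots,T^b\eta\in J_1\} \]
has dimension at least $m_1-(2b+1)\delta$. In particular $\dim W_9>4g_1/9$, so there are $\eta,\eta'\in W_9$ which span $N_1$.

We claim that $T$ has an eigenvalue $\varepsilon\in\C$. Let $\ell$ be the first component of $s_q$; it maps $J_1$ into $H_1$. Suppose first that $\ell$ and $\ell T$ are independent over $\C(C_1)$. For $0\le i\le8$,
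\[ \Delta_i=\ell(T^i\eta)\,\ell(T^{i+1}\eta')-\ell(T^{i+1}\eta)\,\ell(T^i\eta')=(\det T)^i\Delta_0 \]
is a holomorphic quadratic differential, and $\Delta_0\neq0$. So the function $\det T$ has degree at most $(4g_1-4)/8<a_1$, and it is constant. The same argument applies to $\det(T+1)$, so the characteristic polynomial of $T$ has constant coefficients. If instead $\ell T=\varepsilon\ell$ with $\varepsilon\in\C(C_1)$, then $\varepsilon^9\ell(W_9)\subseteq H_1$, and $\varepsilon$ is constant for the same reason. This proves the claim.

If $T\ne\varepsilon$, then $T-\varepsilon$ has rank one over $\C(C_1)$. Its kernel and its image on $W_1$ are then proportional subspaces of $J$. One of them has dimension at least $(m_1-3\delta)/2>4g_1/9$, which is excluded. So $T$ is a complex scalar.

Fix $q'$. We have shown that for general $q$, the maps $s_q\circ E_{q'}$ and $s_q$ on $N_1$ differ by a complex scalar. Comparing first components, $E_{q'}$ is multiplication by a rational function $\rho_j$ on $C_2$. Thus $N_j=\rho_jN_1$, and the functions $\rho_1=1,\rho_2,\dots,\rho_l$ are linearly independent. Let $Q$ be the least effective divisor bounding their poles. Then $h^0(Q)\ge l\ge(g_2-5)/2>g_2/3$, so $h^0(K_2-Q)\le2$ by (F1). Since $\rho_jN_1\subseteq\C(C_1)\otimes H_2$ for all $j$, we get
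\[ J_1\subseteq H_1\otimes H^0(K_2-Q). \]
In a basis $v_1,v_2$ of $H^0(K_2-Q)$, write $\eta=\omega_1\otimes v_1+\omega_2\otimes v_2$ and $\eta'=\omega'_1\otimes v_1+\omega'_2\otimes v_2$, with coefficients in $H_1$. The nonzero quadratic differential $\omega_1\omega_2'-\omega_2\omega_1'$ vanishes at $x(z)$ whenever $z\in Z$ and $v_1(y(z))\ne0$. Hence $2d\le4g_1+2g_2$, contradicting \eqref{eq:num}.
\end{proof}

The subspace given by Proposition~\ref{prop:rigid} can be written as $\sigma\cdot V$, where $L$ is a line bundle on $C_1$, the system $V\subseteq H^0(K_1-L)$ is base-point free, and $\sigma\in H^0(L)\otimes H_2$. Therefore
\begin{equation}\label{eq:adapted}
h^1(L)>\tfrac49g_1,\qquad 0\ne\sigma\in H^0(L)\otimes H_2,\qquad \sigma|_Z=0.
\end{equation}
Consider any pair $(L,\sigma)$ satisfying \eqref{eq:adapted}. By (F1), $h^0(L)\le2$. The vertical and horizontal fibers in the zero divisor of $\sigma$ contain at most $2g_1+2g_2$ points of $Z$, so $\sigma$ is not a decomposable tensor. Thus $h^0(L)=2$. We call the moving part $A$ of $|L|$ a pencil \emph{adapted} to $Z$. Apart from fibers, the zero divisor of $\sigma$ is
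\[ \Sigma=\{(p,q):\ f(p)=f'(q)\}, \]
where $f$ is the map given by $A$ and $\deg f'\le2g_2-2$.

The divisor $\Sigma$ is reduced and irreducible. Indeed, each component has degree at least $a_1$ over $C_2$ by (F2), whereas $\deg A\le g_1+1-h^1(L)<2a_1$. Moreover, \emph{$\Sigma$ is determined by $A$ and the single fiber $Z_t$}. For once $f$ is fixed, two choices of $f'$ agree at $d-4g_1-4g_2>4g_2$ or more points, and so coincide.

\begin{lemma}\label{lem:two}
At most two pencils are adapted to $Z$.
\end{lemma}

\begin{proof}
Let $(L_i,\sigma_i)$, for $i=1,2,3$, satisfy \eqref{eq:adapted}. By the first expression in \eqref{eq:F}, the subspace $\sigma_i\cdot H^0(K_1-L_i)$ of $I$ has rank one. Its restriction to a general horizontal fiber $C_1\times\{q\}$ is a subspace $V_i\subseteq H_1$ of dimension $>4g_1/9$, on which $\Phi'_q$ is multiplication by some $\alpha_i$.

After renumbering, we can find subspaces $V_1'\subseteq V_1$ and $V'_2\subseteq V_2$ of dimension $>g_1/3$ which differ by multiplication by a rational function. If $\alpha_1=\alpha_2$, then $\dim(V_1+V_2)\le g_1/2$ by Lemma~\ref{lem:half}, and we take $V_1'=V_2'=V_1\cap V_2$. If the $\alpha_i$ are distinct, then the $V_i$ meet trivially in pairs and $V_3\cap(V_1\oplus V_2)$ has dimension $>g_1/3$. An element $v_1+v_2$ of this space satisfies $(\alpha_1-\alpha_3)v_1=(\alpha_3-\alpha_2)v_2$, so its two projections will do.

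The base divisors $D_1,D_2$ of $V'_1,V'_2$ are then linearly equivalent, and $h^0(D_i)\le2$ by (F1). Since $D_i$ contains a member of $|L_i|$, the moving parts of $|L_1|$ and $|L_2|$ agree.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Write $Z_t=\varphi^{-1}(u)$ and $Z_{t'}=\varphi^{-1}(u')$. The pair $(u,u')$ is generic over $k_0$, and adaptedness is a constructible condition. Keep $u$ fixed and let $u'$ vary. For general $u'$ there are one or two adapted pencils. We obtain a smooth projective surface $Y$, a dominant map $Y\to\P^2$ of degree at most $2$, and a morphism $Y\to\Pic(C_1)$ which assigns to a general point over $u'$ an adapted pencil $A$. As $Z_t$ is fixed, the corresponding curve $\Sigma=\Sigma_A$ depends only on $A$.

The curve $\Sigma_A$ contains all but at most $2g_1+2g_2<d/2$ points of $\varphi^{-1}(u')$. On the other hand, every component of $Y\times_{\P^2}X$ which dominates $Y$ has degree at least $d/2$ over it. Hence, for a general point of $Y$,
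\begin{equation}\label{eq:contain}
\varphi^{-1}(u')\subseteq\Sigma_A .
\end{equation}
In particular $Y\to\Pic(C_1)$ is not constant, so $Y\to\P^2$ has degree $2$. The sum of the two conjugate pencils defines a rational map from $\P^2$ to $\Pic(C_1)$, which is constant. The $1$-forms pulled back from $\Pic(C_1)$ are therefore anti-invariant. Their wedge products are invariant holomorphic $2$-forms, so they vanish. It follows that the image of $Y$ in $\Pic(C_1)$ is a curve.

For general $A$ on this curve, the fiber of $Y$ over $A$ maps onto a plane curve $R_A$. The $R_A$ have fixed degree, so the divisors $\varphi^*R_A$ are linearly equivalent. By \eqref{eq:contain}, $\varphi^*R_A$ is a positive multiple of $\Sigma_A$ plus an effective divisor supported on a fixed finite set of curves. The class of $\Sigma_A$ in $\Pic(X)$ thus takes only finitely many values. But this class restricts to $A$ on a horizontal fiber, and $A$ varies. This contradiction proves Proposition~\ref{prop:main}, and with it Theorem~\ref{thm:B}.
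\end{proof}

\section{Further questions}

The lower bound $5000$ enters in Lemma~\ref{lem:J}, where the error $\sqrt{2g_1}+16$ has to be small enough for Proposition~\ref{prop:rigid} and Lemma~\ref{lem:two}. Small genera will need a different argument.

\begin{question}
Does $\irr(C_1\times C_2)=a_1a_2$ hold for very general curves of all genera $g_1,g_2\ge2$?
\end{question}

Theorem~\ref{thm:A} determines the least gonality of a correspondence up to an error linear in the genera. In removing this error we used that $\Gamma$ moves in a net.

\begin{question}
Does every curve dominating two very general curves of large genus have gonality at least $a_1a_2$?
\end{question}

For $n$ curves, the analogue of Proposition~\ref{prop:rec}(c) is a relation with $n$ terms, one for each projection. When $n\ge3$ it no longer produces a single companion $F(\eta)$.

\begin{problem}
Show that for fixed $n$, a product of $n$ very general curves has degree of irrationality asymptotic to $g_1\cdots g_n/2^n$ as the genera tend to infinity.
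\end{problem}

\end{document}
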